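\documentclass[11pt]{amsart}
\usepackage{amssymb,mathtools}
\usepackage[T1]{fontenc}
\usepackage[headings]{fullpage}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\numberwithin{equation}{section}
\makeatletter
\def\theenumi{\@alph\c@enumi}
\makeatother

\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{proposition}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{notation}[equation]{Notation}
\newtheorem{example}[equation]{Example}
\newtheorem{remark}[equation]{Remark}

\newcommand{\F}{\mathbb{F}_q}
\newcommand{\Gr}{\mathrm{G}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Sh}{\mathrm{Sh}}
\newcommand{\wt}{\mathrm{wt}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cS}{\mathcal{S}}
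\newcommand{\ext}[1]{{\textstyle\bigwedge^{#1}}}
\newcommand{\qbin}[2]{\genfrac{[}{]}{0pt}{}{#1}{#2}_q}

\title[Levi Degenerations of Families of Subspaces]{Levi Degenerations of Families of Subspaces, Compression to Schubert Unions, and the Erd\H{o}s Matching Problem over Finite Fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\cF$ be a family of $k$-dimensional subspaces of $\F^n$. We degenerate the span of its Pl\"ucker vectors along Levi subgroups $\GL_{n-1}\times\GL_1$. This replaces $\cF$ by a union of Schubert varieties that is at least as large and obeys the same upper bounds on dimensions of sums. Using this compression we find, for all $q,n,k,m$ and all $r\ge3$, the largest families in which any $r$ members span at most $m$ dimensions. In particular we prove the vector space analogue of the Erd\H{o}s matching conjecture, in its direct sum form, and a complete theorem on $r$-wise $\ell$-intersecting families of subspaces. We also show that all higher weights of Grassmann codes and Schubert codes are computed by Schubert unions.
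\end{abstract}
\maketitle

\section{Introduction}

Let $q$ be a prime power and $V=\F^n$. For $1\le k\le n-1$, write $\Gr_{k,n}$ for the set of $k$-dimensional subspaces of $V$; it has $\qbin{n}{k}$ elements. It is a disjoint union of Schubert cells, indexed by the set $I_{k,n}$ of $k$-element subsets of $[n]=\{1,\ldots,n\}$. The cells indexed by an order ideal $\cA$ of the Bruhat order form a \emph{Schubert union} $X(\cA)$.

Call a family $\cF\subseteq\Gr_{k,n}$ \emph{$(r,m)$-bounded} if
\[
\dim(U_1+\cdots+U_r)\le m\qquad\text{for all }U_1,\ldots,U_r\in\cF .
\]
Our aim is to find the largest such families. The question is nontrivial when $k\le m<\min(n,rk)$.

For subsets in place of subspaces, the case $r=2$ is the Erd\H{o}s--Ko--Rado problem \cite{EKR}, the case $m=rk-1$ is the Erd\H{o}s matching conjecture \cite{Er}, and the general case is studied in \cite{FK}. For subspaces, the case $r=2$ was solved by Hsieh \cite{Hs} and Frankl and Wilson \cite{FW}, and the case $m=n-1$ by Chowdhury and Patk\'os \cite{CP}. The basic tool for subsets is shifting \cite{Fr}. The lack of such a tool for subspaces is a recognized obstacle (cf.\ \cite{CP}).

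We obtain one from an idea of Hodges and Lakshmibai \cite{HL}. They sort the Pl\"ucker indices into classes, according to the number of entries in each block of a Levi subgroup. They then filter the coordinate ring of a Schubert variety by these classes and study the graded pieces. We apply the filtration by classes to an arbitrary linear section of the Grassmannian over $\F$.

The first step is to replace $\cF$ by the span $M\subseteq\ext{k}V$ of its Pl\"ucker vectors. Being $(r,m)$-bounded is a multilinear condition on these vectors, so it passes to $M$. It then passes to the associated graded space of $M$.

The second step is a count. Passing to an associated graded space can destroy rational points (cf.\ Example \ref{ex:fail}). For the Levi subgroup $\GL_{n-1}\times\GL_1$, however, their number never drops (cf.\ Proposition \ref{prop:count}). Repeating this degeneration leads to a Schubert union $X(\cA)$ that is $(r,m)$-bounded and at least as large as $\cF$ (cf.\ Theorem \ref{thm:compress}).

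What remains is a problem about shifted families of sets, in which a set is weighted by the size of its Schubert cell. These weights are powers of $q\ge2$, and they fall off quickly enough for the problem to be solved exactly. The outcome is our main result (cf.\ Section \ref{subsec:main}).

\begin{theorem}\label{thm:main}
Let $r\ge3$ and $k\le m<\min(n,rk)$. Write $m-k=(r-1)a+b$ with $0\le b<r-1$. The $(r,m)$-bounded families of largest size in $\Gr_{k,n}$ are exactly the following.
\begin{enumerate}
\item If $n<rk+\max(b,1)$: the families $\{U\mid U\subseteq S\}$, where $\dim S=m$.
\item If $n\ge rk+\max(b,1)$: the families $\{U\mid \dim(U\cap S)\ge k-a\}$, where $\dim S=m-ra$.
\end{enumerate}
\end{theorem}

There are three applications. First, for $n\ge k(s+1)$, the largest family in $\Gr_{k,n}$ without $s+1$ members whose sum is direct has size
\begin{equation}\label{eq:emc}
\max\left\{\qbin{k(s+1)-1}{k},\ \ \qbin{n}{k}-q^{ks}\qbin{n-s}{k}\right\}.
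\end{equation}
This is the analogue of the formula conjectured by Erd\H{o}s (cf.\ Corollary \ref{cor:emc}). Second, by duality we determine the largest $r$-wise $\ell$-intersecting families of subspaces (cf.\ Corollary \ref{cor:intersect}). Third, the compression shows that the higher weights of Grassmann codes are always computed by Schubert unions, which answers a question of Hansen, Johnsen and Ranestad \cite{HJR1,HJR2} (cf.\ Corollary \ref{cor:codes}).

Section 2 collects preliminaries on Schubert unions, shifting and bounded families. Section 3 constructs the degenerations and proves the compression theorem. Section 4 solves the weighted problem and derives Theorem \ref{thm:main} and the applications. It ends with a comparison with earlier work.

\section{Preliminaries}
\numberwithin{equation}{subsection}

\subsection{The Grassmannian and its Schubert unions}\label{subsec:grass}

Let $e_1,\ldots,e_n$ be the standard basis of $V$. We write $\tau\in I_{k,n}$ as an increasing sequence $(\tau_1,\ldots,\tau_k)$ and put $e_\tau=e_{\tau_1}\wedge\cdots\wedge e_{\tau_k}$. In the Bruhat order, $\sigma\le\tau$ means $\sigma_j\le\tau_j$ for all $j$. An \emph{order ideal} is a subset of $I_{k,n}$ that is closed downwards.

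The \emph{Pl\"ucker vector} $\omega_U$ of a subspace $U$ is a generator of its top exterior power. For a linear subspace $M\subseteq\ext{k}V$, set
\[
X(M)=\{U\in\Gr_{k,n}\mid\omega_U\in M\}.
\]
For $\cA\subseteq I_{k,n}$, let $M_\cA$ be the span of the $e_\tau$ with $\tau\in\cA$.

Each $U\in\Gr_{k,n}$ has a unique basis of the form $u_j\in e_{\tau_j}+\langle e_i\mid i<\tau_j,\ i\notin\tau\rangle$, $1\le j\le k$, for a unique $\tau\in I_{k,n}$. The subspaces with a given $\tau$ form the \emph{Schubert cell} $\Omega_\tau$, and
\[
|\Omega_\tau|=q^{\sum_j(\tau_j-j)}.
\]
For $U\in\Omega_\tau$ we have $u_1\wedge\cdots\wedge u_k\in e_\tau+\langle e_\sigma\mid\sigma<\tau\rangle$. So for an order ideal $\cA$,
\[
X(\cA):=\bigsqcup_{\tau\in\cA}\Omega_\tau=X(M_\cA).
\]

For a subspace $S\subseteq V$ and $1\le i\le\min(k,\dim S)$, put $M(S,i)=\ext{i}S\wedge\ext{k-i}V$. If $S=\langle e_1,\ldots,e_p\rangle$, this is $M_\cA$ for the order ideal $\cA=\{\tau\mid\tau_i\le p\}$. After a change of basis we obtain, for every $S$,
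\begin{equation}\label{eq:special}
X(M(S,i))=\{U\in\Gr_{k,n}\mid\dim(U\cap S)\ge i\}.
\end{equation}

\subsection{Shifting}\label{subsec:shift}

Let $\cA\subseteq I_{k,n}$ and $i<j$. The \emph{shift} $\Sh_{ij}\cA$ is obtained by replacing $\tau\in\cA$ with $\tau'=(\tau\setminus\{j\})\cup\{i\}$ whenever $j\in\tau$, $i\notin\tau$ and $\tau'\notin\cA$. It has the same cardinality as $\cA$.

A shift that changes $\cA$ lowers the sum of all entries of all its members. The covering relations of the Bruhat order replace one entry $j$ by $j-1$, so a family fixed by all shifts is an order ideal. Hence finitely many shifts turn any $\cA$ into an order ideal.

\subsection{Bounded families}\label{subsec:bounded}

We grade $\bigwedge V$ and its tensor powers by the degree in $e_j$. A subspace is \emph{$j$-graded} if it is spanned by homogeneous elements for this grading.

\begin{lemma}\label{lem:multilinear}
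Let $m<rk$. There is a subspace $K_{r,m}\subseteq(\ext{k}V)^{\otimes r}$, stable under $\GL(V)$ and $j$-graded for every $j$, such that for $U_1,\ldots,U_r\in\Gr_{k,n}$,
\[
\dim(U_1+\cdots+U_r)\le m\iff\omega_{U_1}\otimes\cdots\otimes\omega_{U_r}\in K_{r,m}.
\]
\end{lemma}

\begin{proof}
Write $\iota_\phi$ for contraction with $\phi\in\bigwedge V^*$. Let $K_{r,m}$ be the common kernel of the linear maps
\[
\omega_1\otimes\cdots\otimes\omega_r\longmapsto\iota_{\phi_1}\omega_1\wedge\cdots\wedge\iota_{\phi_r}\omega_r,
\]
where $\phi_l\in\ext{k-d_l}V^*$, $0\le d_l\le k$ and $d_1+\cdots+d_r=m+1$. It is stable under $\GL(V)$. It suffices to take the $\phi_l$ to be monomials in the dual basis. The maps are then homogeneous, so $K_{r,m}$ is $j$-graded.

As $\phi_l$ varies, $\iota_{\phi_l}\omega_{U_l}$ runs through $\ext{d_l}U_l$. The images of $\omega_{U_1}\otimes\cdots\otimes\omega_{U_r}$ therefore span $\ext{m+1}(U_1+\cdots+U_r)$. This space vanishes exactly when the sum has dimension at most $m$.
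\end{proof}

We will quote two known results, each for one boundary case.

\begin{theorem}\label{thm:known}
Let $\cF\subseteq\Gr_{k,n}$.
\begin{enumerate}
\item \textup{(cf.\ \cite{FW})} If $n\ge2k$ and any two members of $\cF$ meet nontrivially, then $|\cF|\le\qbin{n-1}{k-1}$.
\item \textup{(cf.\ \cite{CP})} If $r\ge3$, $n\le rk$ and $\cF$ is $(r,n-1)$-bounded, then $|\cF|\le\qbin{n-1}{k}$. Equality holds only if $\cF$ consists of all $k$-dimensional subspaces of a hyperplane.
\end{enumerate}
\end{theorem}

In \cite{CP}, part (b) is stated for the annihilators of the members of $\cF$, which form an $r$-wise intersecting family.

\section{Degeneration results}

In this section we compress an arbitrary linear section of $\Gr_{k,n}$ to a Schubert union.

\subsection{Blocks, classes, and the associated graded space}

Fix $j\in[n]$ and let $H_j=\langle e_i\mid i\ne j\rangle$. The Levi subgroup $\GL(H_j)\times\GL(\F e_j)$ has the two blocks $[n]\setminus\{j\}$ and $\{j\}$. In the language of \cite{HL} there are two classes of indices $\tau$: those that avoid $j$ and those that contain it. They give the decomposition
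\[
\ext{k}V=\ext{k}H_j\ \oplus\ \bigl(\ext{k-1}H_j\wedge e_j\bigr).
\]
Let $\pi_j$ be the projection onto the second summand. The \emph{leading term} of $\omega$ is $\pi_j\omega$ if this is nonzero, and $\omega$ otherwise.

\begin{definition}
For a linear subspace $M\subseteq\ext{k}V$, put $M'=M\cap\ext{k}H_j$, and define $M''\subseteq\ext{k-1}H_j$ by $\pi_jM=M''\wedge e_j$. The \emph{Levi degeneration} of $M$ at $j$ is
\[
D_jM=M'\oplus(M''\wedge e_j).
\]
\end{definition}

Thus $D_jM$ is the associated graded space of $M$ for the filtration by classes. It is spanned by the leading terms of the elements of $M$, and $\dim D_jM=\dim M$. The operation $D_j$ preserves inclusions, and it fixes exactly the $j$-graded subspaces.

For $i<j$, let $g_{ij}\in\GL(V)$ send $e_j$ to $e_j+e_i$ and fix the other basis vectors.

\begin{lemma}\label{lem:formal}
Let $M\subseteq\ext{k}V$ be a linear subspace.
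\begin{enumerate}
\item $D_n\cdots D_1M=M_\cA$ for some $\cA\subseteq I_{k,n}$.
\item $D_i(g_{ij}M_\cA)=M_{\Sh_{ij}\cA}$ for all $\cA\subseteq I_{k,n}$ and $i<j$.
\item If $M^{\otimes r}\subseteq K_{r,m}$, then $(D_jM)^{\otimes r}\subseteq K_{r,m}$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) The projections $\pi_i$ commute. So if $M$ is stable under $\pi_i$, then so is $D_jM=(M\cap\ker\pi_j)\oplus\pi_jM$. Hence $D_n\cdots D_1M$ is stable under every $\pi_i$. The product of the $\pi_i$ with $i\in\tau$ is the projection onto $\F e_\tau$, and the claim follows.

(b) Let $\tau\in\cA$. If $j\notin\tau$ or $i\in\tau$, then $g_{ij}e_\tau=e_\tau$. Otherwise $g_{ij}e_\tau=e_\tau\pm e_{\tau'}$, with $\tau'$ as in Section \ref{subsec:shift}, and $g_{ij}e_{\tau'}=e_{\tau'}$. If $\tau'\in\cA$, this gives $e_\tau\in g_{ij}M_\cA$. If $\tau'\notin\cA$, we use instead that the leading term of $g_{ij}e_\tau$ at $i$ is $\pm e_{\tau'}$. So $D_i(g_{ij}M_\cA)$ contains $M_{\Sh_{ij}\cA}$, and the dimensions agree.

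(c) Let $\omega_1,\ldots,\omega_r\in M$ be nonzero. The tensor product of their leading terms is the component of highest degree in $e_j$ of $\omega_1\otimes\cdots\otimes\omega_r$. It lies in $K_{r,m}$ because $K_{r,m}$ is $j$-graded.
\end{proof}

\subsection{Rational points under degeneration}

The next proposition is the heart of the method.

\begin{proposition}\label{prop:count}
We have $|X(M)|\le|X(D_jM)|$. If equality holds, then for every decomposable $\eta\in M''$ there is an $h\in H_j$ with $\eta\wedge(e_j+h)\in M$.
\end{proposition}

\begin{proof}
A subspace $U\subseteq H_j$ belongs to $X(M)$ if and only if $\omega_U\in M'$. The same criterion applies to $X(D_jM)$.

We sort the other $U\in\Gr_{k,n}$ by $U'=U\cap H_j$, which has dimension $k-1$. Fix $U'$ and put $\eta=\omega_{U'}$. The subspaces $U$ in question correspond bijectively to the classes of $h$ in $H_j/U'$, through
\[
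\omega_U=\eta\wedge(e_j+h)=\eta\wedge e_j+\eta\wedge h.
\]
If $\eta\notin M''$, none of them lies in $X(M)$ or in $X(D_jM)$.

Suppose $\eta\in M''$, and let $Z=\{h\in H_j\mid\eta\wedge h\in M'\}$. This is a linear subspace containing $U'$. We have $\eta\wedge(e_j+h)\in D_jM$ exactly when $h\in Z$. The set of $h$ with $\eta\wedge(e_j+h)\in M$ is either empty or a coset of $Z$. So $U'$ contributes $|Z/U'|$ points to $X(D_jM)$, and either $0$ or $|Z/U'|$ points to $X(M)$. Summing over $U'$ proves both statements.
\end{proof}

\begin{example}\label{ex:fail}
It matters that one block has size one. Take $k=2$, $n=4$ and the blocks $\{1,2\}$ and $\{3,4\}$, and grade by the total degree in $e_3,e_4$. Let $M$ be spanned by $e_3\wedge e_4$ and $(e_3+e_2)\wedge(e_4+e_1)$, so that $|X(M)|=2$. The associated graded space is spanned by $e_3\wedge e_4$ and $e_2\wedge e_4-e_1\wedge e_3$. By the Pl\"ucker relation it contains only one point of $\Gr_{2,4}$.
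\end{example}

To identify the extremal families we also need to undo a degeneration.

\begin{proposition}\label{prop:rigid}
Suppose that $|X(M)|=|X(D_jM)|$ and $D_jM=M(S,i)$. Then $M=M(S_1,i)$ for a subspace $S_1$ with $\dim S_1=\dim S$.
\end{proposition}

\begin{proof}
Write $H=H_j$. We may assume that $S\subseteq H$ or $e_j\in S$. Indeed, if $S\not\subseteq H$, put $S_0=(S\cap H)\oplus\F e_j$. Then $S=gS_0$ for some $g$ that is the identity on $H$ and on $V/H$. Such a $g$ does not change leading terms. Since $M(S,i)$ and $M(S_0,i)$ are both $j$-graded,
\[
M(S,i)=D_jM(S,i)=D_jM(S_0,i)=M(S_0,i).
\]

\noindent\textbf{Case 1:} $S\subseteq H$. Then $M'=\ext{i}S\wedge\ext{k-i}H$ and $M''=\ext{i}S\wedge\ext{k-1-i}H$, the latter being zero if $i=k$. So $M''$ is spanned by decomposable vectors, and $M''\wedge H\subseteq M'$. Proposition \ref{prop:count} gives $M''\wedge e_j\subseteq M$. Hence $M=D_jM$.

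\noindent\textbf{Case 2:} $S=S'\oplus\F e_j$ with $S'\subseteq H$. Then $M'=\ext{i}S'\wedge\ext{k-i}H$ and $M''=\ext{i-1}S'\wedge\ext{k-i}H$. Define a linear map $\varphi:M''\to\ext{k}H/M'$ by the condition $\eta\wedge e_j+\varphi(\eta)\subseteq M$. By Proposition \ref{prop:count},
\begin{equation}\label{eq:local}
\varphi(\eta)\in\eta\wedge H\pmod{M'}\qquad\text{for every decomposable }\eta\in M''.
\end{equation}
We show that a single vector of $H$ serves for all $\eta$.

Choose a basis $\{f_x\}$ of $H$, indexed by $Y_1\sqcup Y_2$, such that the $f_x$ with $x\in Y_1$ form a basis of $S'$. Then $M''$ has as a basis the monomials $f_I$ with $|I|=k-1$ and $|I\cap Y_1|\ge i-1$. If $|I\cap Y_1|\ge i$, then $f_I\wedge H\subseteq M'$, and so $\varphi(f_I)=0$. Call $I$ \emph{tight} if $|I\cap Y_1|=i-1$. For tight $I$, \eqref{eq:local} gives unique scalars $\gamma_{I,x}$ with
\[
\varphi(f_I)=\sum_{x\in Y_2\setminus I}\gamma_{I,x}\,f_I\wedge f_x .
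\]

Let $I=J\cup\{u\}$ and $I'=J\cup\{v\}$ be distinct tight sets. Choose the signs so that $f_I=f_J\wedge f_u$ and $f_{I'}=f_J\wedge f_v$. The vector $f_I+f_{I'}$ is decomposable, so
\[
\varphi(f_I)+\varphi(f_{I'})=(f_I+f_{I'})\wedge h\pmod{M'}
\]
for some $h\in H$. Let $x\in Y_2\setminus(I\cup I')$, and compare the coefficients of $f_I\wedge f_x$ and of $f_{I'}\wedge f_x$. Both $\gamma_{I,x}$ and $\gamma_{I',x}$ equal the coefficient of $f_x$ in $h$.

Any two tight sets avoiding $x$ are joined by a chain of such exchanges through tight sets avoiding $x$. So $\gamma_{I,x}=\gamma_x$ does not depend on $I$; we set $\gamma_x=0$ if no tight set avoids $x$. With $h_0=\sum_{x\in Y_2}\gamma_xf_x$ we get $\varphi(\eta)=\eta\wedge h_0$ for all $\eta\in M''$. Therefore
\[
M=M'+M''\wedge(e_j+h_0)=M\bigl(S'\oplus\F(e_j+h_0),\,i\bigr).\qedhere
\]
\end{proof}

\subsection{The compression theorem}

\begin{theorem}\label{thm:compress}
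For every linear subspace $M\subseteq\ext{k}V$ there is an order ideal $\cA\subseteq I_{k,n}$ with the following properties.
\begin{enumerate}
\item $|\cA|=\dim M$ and $|X(M)|\le|X(\cA)|$.
\item If $M$ is spanned by the Pl\"ucker vectors of an $(r,m)$-bounded family, then $X(\cA)$ is $(r,m)$-bounded.
\item If $M\subseteq M_\cS$ for an order ideal $\cS$, then $\cA\subseteq\cS$.
\item If $|X(M)|=|X(\cA)|$ and $M_\cA=M(S,i)$, then $M=M(S_1,i)$ with $\dim S_1=\dim S$.
\end{enumerate}
\end{theorem}

\begin{proof}
First apply $D_1,\ldots,D_n$. By Lemma \ref{lem:formal}(a) the result is spanned by monomials $e_\tau$. Then shift its index set until it becomes an order ideal $\cA$. By Lemma \ref{lem:formal}(b), we have passed from $M$ to $M_\cA$ by a finite sequence of operations, each of which is a $D_j$ or a $g_{ij}$.

(a) All operations preserve the dimension. The $g_{ij}$ preserve the number of points, and the $D_j$ do not decrease it by Proposition \ref{prop:count}.

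(b) There is nothing to prove if $m\ge rk$. Otherwise Lemma \ref{lem:multilinear} and multilinearity give $M^{\otimes r}\subseteq K_{r,m}$. This inclusion is preserved by the $g_{ij}$, and by the $D_j$ according to Lemma \ref{lem:formal}(c). So $M_\cA^{\otimes r}\subseteq K_{r,m}$, and we apply Lemma \ref{lem:multilinear} again.

(c) The space $M_\cS$ is fixed by every $D_j$ and every $g_{ij}$.

(d) The number of points is the same at every stage. Go back through the sequence, using Proposition \ref{prop:rigid} for each $D_j$ and the identity $g^{-1}M(S,i)=M(g^{-1}S,i)$ for each $g=g_{ij}$.
\end{proof}

\section{Extremal consequences of the degeneration}

By Theorem \ref{thm:compress}, the proof of Theorem \ref{thm:main} comes down to comparing Schubert unions. We make this comparison first and then turn to the applications.

\subsection{The candidate order ideals}

\begin{notation}
Through Section \ref{subsec:main}, let $r,m,a,b$ be as in Theorem \ref{thm:main}, and put
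\[
s=r-1\ge2,\qquad t=k-a\ge1,\qquad y=n-m\ge1,\qquad\delta=st-y=rk+b-n,\qquad z=1/q\le\tfrac12.
\]
To $\tau\in I_{k,n}$ attach the partition $\mu(\tau)$ with parts $\mu_j=n-k+j-\tau_j$. This is a bijection onto the partitions with at most $k$ parts, each of size at most $n-k$. For $\cA\subseteq I_{k,n}$ put
\[
\wt(\cA)=\sum_{\tau\in\cA}z^{|\mu(\tau)|}.
\]
For an order ideal we then have $|X(\cA)|=q^{k(n-k)}\wt(\cA)$.
\end{notation}

Call an order ideal \emph{admissible} if the union of any $r$ of its members has at most $m$ elements. If $X(\cA)$ is $(r,m)$-bounded, then $\cA$ is admissible, as one sees from the coordinate subspaces in $X(\cA)$.

\begin{definition}
For $t\le i\le k$, put $p_i=m-r(k-i)$, $h_i=y+s(k-i)$ and $c_i=ih_i$, and let
\[
\cB_i=\{\tau\mid\tau_i\le p_i\}=\{\tau\mid\mu_i\ge h_i\}.
\]
\end{definition}

Note that $p_i\ge i$. The Schubert variety $X(\cB_i)$ consists of the subspaces meeting $\langle e_1,\ldots,e_{p_i}\rangle$ in dimension at least $i$. It is $(r,m)$-bounded, because $p_i+r(k-i)=m$. The two kinds of family in Theorem \ref{thm:main} are the translates of $X(\cB_k)$ and of $X(\cB_t)$. A direct computation gives
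\begin{equation}\label{eq:exponents}
c_i-c_t=(i-t)\bigl(s(k-i)-\delta\bigr),\qquad c_i-c_k=(k-i)\bigl(s(i-t)+\delta\bigr).
\end{equation}

We encode $\tau\in\cB_i$ by its \emph{$i$-pair} of partitions
\[
\kappa=(\mu_1-h_i,\ldots,\mu_i-h_i),\qquad\rho=(\mu_{i+1},\ldots,\mu_k).
\]
Then $|\mu|=c_i+|\kappa|+|\rho|$. The pairs that occur are those in which $\kappa$ has at most $i$ parts, $\rho$ has at most $k-i$ parts, and
\begin{equation}\label{eq:pairs}
\kappa_1\le m-k-s(k-i),\qquad\rho_1\le h_i+\kappa_i.
\end{equation}

Let $\Delta_i$ be the staircase partition $(i-1,i-2,\ldots,1,0)$. Part (a) of the next lemma is a standard fact about shifted families (cf.\ \cite{Fr,FK}).

\begin{lemma}\label{lem:cover}
Let $\cA$ be an admissible order ideal.
\begin{enumerate}
\item $\cA\subseteq\cB_t\cup\cdots\cup\cB_k$.
\item Suppose $y\ge2$ and $\cA\not\subseteq\cB_i$. Then $\cA$ contains no element of $\cB_i$ whose $i$-pair satisfies $\kappa\subseteq\Delta_i$ and $\rho\subseteq\Delta_{k-i+1}$.
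\end{enumerate}
\end{lemma}

\begin{proof}
In both parts we produce $r$ members of $\cA$ that cover $[m+1]$, which is a contradiction.

(a) Suppose $\tau\in\cA$ lies in no $\cB_i$. Put $\beta_j=m+1-r(k-j)$ for $1\le j\le k$. For $j\ge t$ we have $\tau_j\ge\beta_j$ by assumption. For $j<t$ we have $s(k-j)>m-k$, so $\beta_j\le j\le\tau_j$. For $0\le l<r$, define $\sigma^l$ by
\begin{equation}\label{eq:sigma}
\sigma^l_j=\max(j,\ \beta_j-l).
\end{equation}
This sequence is strictly increasing and $\sigma^l\le\tau$, so $\sigma^l\in\cA$.

Since $m+1\le rk$, each $x\in[m+1]$ equals $\beta_j-l$ for some $1\le j\le k$ and $0\le l<r$. If $x\ge j$, then $x=\sigma^l_j$. If $x<j$, then $\beta_x-l<x$, and so $x=\sigma^l_x$. Thus the $\sigma^l$ cover $[m+1]$.

(b) Write $p=p_i$. Some member of $\cA$ has $i$th entry greater than $p$. Hence $\cA$ contains
\[
\varepsilon=(1,\ldots,i-1,\ p+1,\ldots,p+1+k-i).
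\]
Suppose $\tau\in\cA\cap\cB_i$ has $\kappa\subseteq\Delta_i$ and $\rho\subseteq\Delta_{k-i+1}$. This says that $\tau_j\ge p-2(i-j)$ for $j\le i$, and $\tau_j\ge n-1-2(k-j)$ for $j>i$. Since $s\ge2$ and $n-1\ge m+1$, we get $\tau_j\ge\beta_j$ for all $j$, where now
\[
\beta_j=p-s(i-j)\quad(j\le i),\qquad\beta_j=m+1-s(k-j)\quad(j>i).
\]
The sequence $\beta$ is strictly increasing. So \eqref{eq:sigma} defines members $\sigma^0,\ldots,\sigma^{s-1}$ of $\cA$.

An element $x$ of $[m+1]\setminus\varepsilon$ satisfies $i\le x\le p$ or $p+k-i+2\le x\le m+1$. In the first case $p-x\le p-i=m-rk+si<si$, so $x=\beta_j-l$ with $1\le j\le i$ and $0\le l<s$. The second range consists exactly of the $s(k-i)$ numbers $\beta_j-l$ with $i<j\le k$ and $0\le l<s$. In both cases $x\ge j$, so $x=\sigma^l_j$. Thus $\varepsilon,\sigma^0,\ldots,\sigma^{s-1}$ cover $[m+1]$.
\end{proof}

\subsection{Comparing weights}

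We use the generating functions
\[
P_i=\prod_{j=1}^{i}\frac{1}{1-z^j},\qquad C_i=\sum_{\kappa\subseteq\Delta_i}z^{|\kappa|},\qquad R_{i,j}=P_iP_j-C_iC_{j+1}.
\]
The series $P_i$ counts partitions with at most $i$ parts. The series $R_{i,j}$ counts pairs $(\kappa,\rho)$, with at most $i$ and $j$ parts respectively, such that $\kappa\not\subseteq\Delta_i$ or $\rho\not\subseteq\Delta_{j+1}$. So $R_{i,j}$ has nonnegative coefficients and is divisible by $z$. For $i\ge2$, the series $R_{i,0}$ is divisible by $z^2$.

Counting $i$-pairs gives $\wt(\cB_i)\le z^{c_i}P_iP_{k-i}$. If $y\ge2$ and $\cA$ is admissible, Lemma \ref{lem:cover}(b) gives
\begin{equation}\label{eq:remainder}
\wt(\cA\cap\cB_i)\le z^{c_i}R_{i,k-i}\qquad\text{whenever }\cA\not\subseteq\cB_i.
\end{equation}

At $z=\frac12$ we have
\[
P_1=2,\quad P_2=\tfrac83,\quad P_3=\tfrac{64}{21},\quad P_i<\tfrac{32}{31}P_5<3.47\ \text{ for all }i,
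\]
\[
C_1=1,\quad C_2=\tfrac32,\quad C_3=\tfrac{17}{8},\quad C_i\ge C_4=\tfrac{171}{64}>2.67\ \text{ for }i\ge4.
\]
Substituting these values gives the following upper bounds for $R_{i,j}$ at $z=\frac12$.
\begin{equation}\label{eq:table}
\begin{array}{c|cccc}
 & i=1 & i=2 & i=3 & i\ge4\\ \hline
j=0 & 1.00 & 1.17 & 0.93 & 0.80\\
j=1 & 2.50 & 3.09 & 2.91 & 2.94\\
j=2 & 3.21 & 3.93 & 3.62 & 3.58\\
j\ge3 & 4.27 & 5.25 & 4.91 & 4.92
\end{array}
\end{equation}

\begin{proposition}\label{prop:other}
Suppose $a\ge1$ and $y\ge2$. Let $\cA$ be an admissible order ideal contained in neither $\cB_t$ nor $\cB_k$. Then $\wt(\cA)<\max\{\wt(\cB_t),\wt(\cB_k)\}$.
\end{proposition}

\begin{proof}
Put $i_0=t$ if $\delta\le0$, and $i_0=k$ if $\delta\ge1$. We show that $\wt(\cA\setminus\cB_{i_0})<\wt(\cB_{i_0}\setminus\cA)$.

We begin with the right side. If $i_0=t$, consider the $t$-pairs $(\emptyset,\rho)$ with $\rho=\emptyset,(1)$, and also with $\rho=(2),(1,1)$ when $a\ge2$. If $i_0=k$, consider the $k$-pairs $(\kappa,\emptyset)$ with $\kappa=\emptyset,(1)$, and also with $\kappa=(2),(1,1)$ when $k\ge3$. These pairs satisfy \eqref{eq:pairs}, since $h_t\ge2$ and $m-k\ge2$. By Lemma \ref{lem:cover}(b), the corresponding elements are missing from $\cA$. Hence $\wt(\cB_{i_0}\setminus\cA)\ge z^{c_{i_0}}\Lambda(z)$, where
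\[
\Lambda(z)=\begin{cases}1+z&\text{if $i_0=t$ and $a=1$, or if $i_0=k=2$,}\\ 1+z+2z^2&\text{otherwise.}\end{cases}
\]
Thus $\Lambda(\frac12)$ is $\frac32$ in the first case and $2$ in the second.

We will bound the left side by $z^{c_{i_0}}\Phi(z)$, where $\Phi$ is a power series with nonnegative coefficients that is divisible by $z^2$. Then $\Phi/z^2$ is nondecreasing in $z$ and $\Lambda/z^2$ is decreasing. It is therefore enough to check that $\Phi(\frac12)<\Lambda(\frac12)$.

\noindent\textbf{Case 1:} $\cA\subseteq\cB_i$ for some $t<i<k$. Then $a\ge2$ and $k\ge3$, so $\Lambda(\frac12)=2$. By \eqref{eq:exponents}, $c_i-c_{i_0}\ge2(k-i)$, and we may take $\Phi=z^{2(k-i)}P_{k-i}P_i$. At $z=\frac12$ we have $z^{2j}P_j\le2^{-j}$. So $\Phi(\frac12)<3.47/2<2$.

In the remaining cases $\cA$ lies in no $\cB_i$. Lemma \ref{lem:cover}(a) and \eqref{eq:remainder} then give
\[
\wt(\cA\setminus\cB_{i_0})\le\sum_{i\ne i_0}z^{c_i}R_{i,k-i}.
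\]

\noindent\textbf{Case 2:} $\cA$ lies in no $\cB_i$, and $\delta\le0$. By \eqref{eq:exponents} we may take
\[
\Phi=R_{k,0}+\sum_{t<i<k}z^{2(i-t)(k-i)}R_{i,k-i}.
\]
Each exponent in the sum is at least $2(a-1)$. From \eqref{eq:table},
\[
\Phi(\tfrac12)\le\begin{cases}1.17<\frac32&\text{if }a=1,\\ 0.93+3.09/4<2&\text{if }a=2,\\ 0.80+5.25\,(a-1)\,4^{1-a}<2&\text{if }a\ge3.\end{cases}
\]

\noindent\textbf{Case 3:} $\cA$ lies in no $\cB_i$, and $\delta\ge1$. By \eqref{eq:exponents} we may take
\[
\Phi=\sum_{t\le i<k}z^{(k-i)(2(i-t)+1)}R_{i,k-i}.
\]
Each exponent is at least $a$. From \eqref{eq:table},
\[
\Phi(\tfrac12)\le\begin{cases}2.50/2<\frac32&\text{if $a=1$ and $k=2$,}\\ 3.09/2<2&\text{if $a=1$ and $k\ge3$,}\\ 3.93/4+3.09/8<2&\text{if }a=2,\\ 5.25\,a\,2^{-a}\le1.97<2&\text{if }a\ge3.\end{cases}
\]
In every case $\Phi(\frac12)<\Lambda(\frac12)$.
\end{proof}

It remains to compare the two surviving candidates.

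\begin{proposition}\label{prop:two}
Suppose $a\ge1$. If $n<rk+\max(b,1)$, then $\wt(\cB_t)<\wt(\cB_k)$. Otherwise $\wt(\cB_t)>\wt(\cB_k)$.
\end{proposition}

\begin{proof}
Let $\Gamma(j,u)$ be the generating function of the partitions with at most $j$ parts, each of size at most $u$. Then $\Gamma(j,u)=P_j\prod_{l=u+1}^{u+j}(1-z^l)$. Since $z\le\frac12$, it follows that
\begin{equation}\label{eq:box}
(1-z^u)P_j<\Gamma(j,u)<P_j\qquad(j\ge1).
\end{equation}
By \eqref{eq:pairs} and \eqref{eq:exponents},
\[
\wt(\cB_k)=z^{c_k}\Gamma(k,sa+b),\qquad\wt(\cB_t)<z^{c_t}\Gamma(t,b)P_a,\qquad c_t-c_k=a\delta .
\]
The inequality $n<rk+\max(b,1)$ holds exactly when $\delta\ge1$ or $\delta=b=0$.

If $\delta\ge1$, we use $z^aP_a\le1$ and $\Gamma(t,b)\le\Gamma(k,sa+b)$ to get $\wt(\cB_t)<\wt(\cB_k)$. If $\delta=b=0$, then $k$ and $sa$ are both at least $a+1$. By \eqref{eq:box},
\[
\Gamma(k,sa)\ge\Gamma(a+1,a+1)>(1-z^{a+1})P_{a+1}=P_a,
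\]
and again $\wt(\cB_t)<\wt(\cB_k)$.

Now suppose that $\delta<0$, or that $\delta=0$ and $b\ge1$. Then $h_t=sk-\delta\ge2k$. Since $a\ge1$, we have $P_a/P_k\ge\prod_{j=2}^{t+1}(1-z^j)$. Since $k\ge t+1$, we have $(1-z^{t+1})^2(1-z^{2k})\ge1-2z^{t+1}$. Together these give
\[
(1-z^{t+1})(1-z^{2k})\frac{P_a}{P_k}\ \ge\ 1-\sum_{j=2}^{t}z^j-2z^{t+1}\ \ge\ 1-z .
\]
Put $T=1+z+\cdots+z^t$. The last display says that $P_k\le T(1-z^{2k})P_a$. So by \eqref{eq:box},
\[
\wt(\cB_k)<z^{c_k}P_k<z^{c_k}\,T\,\Gamma(a,h_t).
\]
If $\delta=0$ and $b\ge1$, the right side is the total weight of the $t$-pairs with $\kappa_1\le1$ and $\rho_1\le h_t$. If $\delta<0$, then $z^{c_k}T\le z^{c_t+1}T<z^{c_t}$, and $z^{c_t}\Gamma(a,h_t)$ is the total weight of the $t$-pairs with $\kappa=\emptyset$. In both cases the right side is at most $\wt(\cB_t)$.
\end{proof}

\subsection{The largest bounded families}\label{subsec:main}

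\begin{proof}[Proof of Theorem \ref{thm:main}]
If $y=1$, then $n\le rk$ and the statement is Theorem \ref{thm:known}(b). Assume $y\ge2$.

Let $\cF$ be an $(r,m)$-bounded family of largest size, and let $M$ be the span of its Pl\"ucker vectors. Let $\cA$ be the order ideal given by Theorem \ref{thm:compress}. Then $X(\cA)$ is $(r,m)$-bounded, so
\[
|\cF|\le|X(M)|\le|X(\cA)|\le|\cF|.
\]
Hence $\cF=X(M)$ and $|X(M)|=|X(\cA)|$. Moreover $\cA$ is admissible, and $\wt(\cA)\ge\wt(\cB_i)$ for all $i$.

If $a=0$, then $t=k$, and Lemma \ref{lem:cover}(a) gives $\cA=\cB_k$. Parts (a) and (b) of the theorem describe the same families in this case. If $a\ge1$, then $\cA$ lies in $\cB_t$ or $\cB_k$ by Proposition \ref{prop:other}. It must therefore equal the heavier of the two. By Proposition \ref{prop:two}, this is $\cB_k$ if $n<rk+\max(b,1)$, and $\cB_t$ otherwise.

So $\cA=\cB_i$ for the asserted $i$, and $M_\cA=M(\langle e_1,\ldots,e_{p_i}\rangle,i)$. Theorem \ref{thm:compress}(d) gives $M=M(S,i)$ with $\dim S=p_i$. By \eqref{eq:special}, $\cF=\{U\mid\dim(U\cap S)\ge i\}$. Conversely, every family of this form is a translate of $\cF$ under $\GL(V)$, and so is also extremal.
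\end{proof}

In the following corollaries the parameters are chosen afresh.

\begin{corollary}\label{cor:emc}
Let $s\ge1$ and $n\ge k(s+1)$. The largest size of a family in $\Gr_{k,n}$ without $s+1$ members whose sum is direct is given by \eqref{eq:emc}.

For $s\ge2$ the extremal families are as follows. If $n<k(s+1)+s-1$, they consist of all $k$-dimensional subspaces of a fixed subspace of dimension $k(s+1)-1$. Otherwise they consist of all $k$-dimensional subspaces that meet a fixed $s$-dimensional subspace nontrivially.
\end{corollary}

\begin{proof}
The condition says that the family is $(s+1,\,k(s+1)-1)$-bounded, and both constructions satisfy it. Exactly $q^{ks}\qbin{n-s}{k}$ members of $\Gr_{k,n}$ meet a given $s$-dimensional subspace trivially. So the sizes of the two constructions are the two numbers in \eqref{eq:emc}.

For $s=1$ the second number is $\qbin{n-1}{k-1}$, and Theorem \ref{thm:known}(a) applies. For $s\ge2$, apply Theorem \ref{thm:main}, in which $a=k-1$ and $b=s-1$.
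\end{proof}

\begin{example}
Take $q=2$ and $k=s=2$, so that no three lines of the family are independent in projective space. For $n=6$, the maximum is $155$, attained by the lines of a hyperplane. For $n=7$, it is $2667-16\cdot155=187$, attained by the lines that meet a fixed line.
\end{example}

A family is \emph{$r$-wise $\ell$-intersecting} if any $r$ of its members meet in dimension at least $\ell$. If $(r-1)n\le rk-\ell$, then all of $\Gr_{k,n}$ has this property.

\begin{corollary}\label{cor:intersect}
Let $r\ge3$, $1\le\ell\le k$ and $(r-1)n>rk-\ell$. Write $k-\ell=(r-1)a+b$ with $0\le b<r-1$. The largest $r$-wise $\ell$-intersecting families in $\Gr_{k,n}$ are exactly the following.
\begin{enumerate}
\item If $(r-1)n>rk-\max(b,1)$: the families $\{U\mid U\supseteq W\}$, where $\dim W=\ell$.
\item Otherwise: the families $\{U\mid\dim(U\cap W)\ge\ell+(r-1)a\}$, where $\dim W=\ell+ra$.
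\end{enumerate}
In particular, if $(r-1)n\ge rk$, the maximum is $\qbin{n-\ell}{k-\ell}$.
\end{corollary}

\begin{proof}
A family is $r$-wise $\ell$-intersecting exactly when the annihilators of its members form an $(r,n-\ell)$-bounded family of $(n-k)$-dimensional subspaces of $V^*$. Apply Theorem \ref{thm:main} to this family, and let $W$ be the annihilator of $S$. In the second case, $\dim(U^\perp\cap S)\ge n-k-a$ is equivalent to $\dim(U+W)\le k+a$. This in turn is equivalent to $\dim(U\cap W)\ge\ell+(r-1)a$.
\end{proof}

\subsection{Grassmann codes and Schubert codes}

Let $\cS\subseteq I_{k,n}$ be a nonempty order ideal. Evaluate the linear forms on $M_\cS$ at one Pl\"ucker vector for each point of $X(\cS)$. The result is a linear code $\mathcal C(\cS)$ of length $|X(\cS)|$ and dimension $|\cS|$. For $\cS=I_{k,n}$ it is the \emph{Grassmann code}, and for $\cS=\{\tau\mid\tau\le w\}$ it is a \emph{Schubert code}. The \emph{higher weight} $d_u$ is the least size of the support of a $u$-dimensional subcode.

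\begin{corollary}\label{cor:codes}
For every $q$, every order ideal $\cS$ and every $1\le u\le|\cS|$,
\[
d_u(\mathcal C(\cS))=\min_{\cA}\ \sum_{\tau\in\cS\setminus\cA}q^{\sum_j(\tau_j-j)},
\]
where $\cA$ runs over the order ideals contained in $\cS$ with $|\cA|=|\cS|-u$.
\end{corollary}

\begin{proof}
The $u$-dimensional subcodes correspond to the subspaces $M\subseteq M_\cS$ of codimension $u$. The support of such a subcode is $X(\cS)\setminus X(M)$. By Theorem \ref{thm:compress}(a) and (c), the largest value of $|X(M)|$ is attained at $M=M_\cA$ for an order ideal $\cA\subseteq\cS$.
\end{proof}

For Grassmann codes, the first and last few higher weights were found in \cite{No,GL}, and the case $k=2$ was settled in \cite{GJPP}. For a Schubert code and $u=1$, the corollary gives $q^{\sum_j(w_j-j)}$, which is Xiang's theorem \cite{Xi}. We do not give a closed form for the minimum in general.

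\begin{remark}
Several ingredients have earlier sources. The filtration by classes comes from \cite{HL}; we need only its simplest instance, in degree one and with two blocks. The use of exterior algebra in extremal problems goes back to Lov\'asz \cite{Lo}. Degenerating a subspace of $\ext{k}V$ to a shifted one is the idea of algebraic shifting \cite{Ka}, and it is applied to intersection problems in \cite{SW,Wo}. The realization of a combinatorial shift as a limit, as in Lemma \ref{lem:formal}(b), is also known (cf.\ \cite{Kn,Wo}). Those arguments control the dimension of $M$. What is added here is control of the number of rational points, in Propositions \ref{prop:count} and \ref{prop:rigid}. Counting subspaces by their intersection with a hyperplane is itself a familiar device in the study of Schubert codes (cf.\ \cite{Xi}).
\end{remark}

\begin{remark}
Some cases of the corollaries were known. Corollary \ref{cor:intersect} follows from \cite{FW} when $n>2k$, and from \cite{CP} when $\ell=1$. Corollary \ref{cor:emc} follows from \cite{FW} when $s=1$, and from \cite{CP} when $n=k(s+1)$. We claim no priority for proposing formula \eqref{eq:emc}. We recall it being conjectured in a recent preprint, with proofs for $k=2$, for $n=k(s+1)$ and for large $n$, but we cannot supply a verified reference. We know of no earlier proof of Theorem \ref{thm:main} or of the three corollaries in their full range.

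Two neighbouring problems are not settled here. Ihringer \cite{Ih} studies a different analogue of the matching problem, in which $s+1$ \emph{pairwise} disjoint members are forbidden; Lemma \ref{lem:multilinear} does not cover that condition. Our estimates also use $q\ge2$ throughout, so they say nothing about the conjecture of Erd\H{o}s for sets.
\end{remark}

\end{document}
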